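\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\eps{\varepsilon}
\newcommand\half{\mbox{$\frac 12$}}
\newcommand\Tr{{\rm Tr}\,}
\newcommand\up{\uparrow}
\newcommand\dn{\downarrow}
\newcommand\Pp{{\cal P}}
\newcommand\Ee{{\cal E}}
\newcommand\Ll{{\cal L}}
\newcommand\dG{{\rm d}\Gamma}
\newcommand\av{{\rm av}\,}
\newcommand\sx{{\sf x}}
\newcommand\sy{{\sf y}}
\newcommand\sM{{\sf M}}
\newcommand\sR{{\sf R}}
\newcommand\tJ{\widetilde J}
\newcommand\tm{\widetilde m}
\renewcommand\rho\varrho
\renewcommand\phi\varphi
\renewcommand\Re{{\rm Re}\,}
\renewcommand\Im{{\rm Im}\,}

\newtheorem{thm}{THEOREM}
\newtheorem{lem}{Lemma}

\begin{document}

\title{\bf Bose--Einstein Condensation in a Dilute Gas of Fermion Pairs:\\ Zero-Range Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

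\begin{abstract}
Bose--Einstein condensation in the thermodynamic limit is proved for the
three-dimensional gas of spin $\half$ fermions with zero-range
interaction and scattering length $a>0$. If the density $\rho$ satisfies
$a^3\rho\ll1$, the density of bound pairs with zero momentum is at least
$\half\rho-C\rho_c(\beta)-o(\rho)$, where $\rho_c(\beta)$ is the critical
density of an ideal Bose gas of pairs. The gas therefore has off-diagonal
long-range order up to temperatures of order $\rho^{2/3}$, and condensation
is asymptotically complete for $T\ll\rho^{2/3}$. The main ingredient is a
set of differential inequalities for the pair susceptibility, derived from
the Lee--Yang property, which carry order from one length scale to the next.
\end{abstract}

\numberwithin{equation}{section}

\section{Introduction and Main Result}

The thermodynamic functions of a repulsive Bose gas at low density are well
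understood. The ground state energy was determined by Dyson \cite{dyson} and
by Lieb and Yngvason \cite{LY}. At temperatures comparable to the critical
one, Seiringer \cite{S} (lower bound) and Yin \cite{yin} (upper bound) showed
that the interaction raises the free energy density by
\begin{equation}\label{sei}
4\pi a\left(2\rho^2-[\rho-\rho_c]_+^2\right)
\end{equation}
to leading order; see \cite{BOS} for an upper bound on the next term. The
quantity $[\rho-\rho_c]_+$ is the condensate density of the ideal gas.
Formula (\ref{sei}) does not imply that the interacting gas has a condensate,
and this question was left open in \cite{S}. For elementary bosons, proofs of
condensation at zero and at small positive temperature appeared recently in
the preprints \cite{OAI}.

The bosons used in experiments are bound states of fermions. The simplest
continuum model in which they are described as such is the two-component Fermi
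gas with {\it zero-range interaction}. For positive scattering length two
fermions form a {\it dimer}. It has long been predicted that at low density the
dimers behave as a dilute Bose gas and condense \cite{leg,NSR,PSS}, and such
condensates have been observed \cite{exp}. Mathematically, the prediction has
been confirmed within BCS and Bogolubov--Hartree--Fock theory \cite{HS,BHS}.
For lattice fermions, pair long-range order has recently been obtained in the
half-filled Hubbard model at strong coupling \cite{neel}. We know of no such
result for a continuum Fermi gas in the thermodynamic limit. In contrast to
the case of elementary bosons, the interaction is attractive, the gas is
stable only because of the Pauli principle, and the weights of the particle
paths have both signs.

We prove here that the dimers condense. Our starting point is that the
partition function has no zeros when a pairing field with positive real part
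is applied. Lee--Yang theorems of this kind for interacting fermions are due to
Rayudu, Misawa, Zhao and Takahashi \cite{RMZT}. Usually they serve to exclude
phase transitions. We show that they also control the error made in trading a
pairing field for additional attraction. This allows us to remove the field
altogether without losing the order.

\subsection{Definition of the Model}

We use units with $\hbar=2m=1$, and define the zero-range interaction by the
usual lattice regularization \cite{WC}. Let $\Lambda=\eps\Z^3/L\Z^3$, with
$L/\eps$ an integer. We write $\int dx=\eps^3\sum_x$, $|\Lambda|=L^3$ and
$\delta(x-y)=\eps^{-3}\delta_{xy}$, and we denote the nearest neighbor
Laplacian by $\Delta$. The fields $\psi_\sigma(x)$, $\sigma\in\{\up,\dn\}$,
satisfy the canonical anticommutation relations
$\{\psi_\sigma(x),\psi^\dagger_{\sigma'}(y)\}=\delta_{\sigma\sigma'}\delta(x-y)$.
With $\dG$ denoting second quantization for both spin directions, the
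Hamiltonian is
\begin{equation}\label{ham}
H=\dG(-\Delta-\mu)-g\int_\Lambda dx\,
\psi^\dagger_\up(x)\psi^\dagger_\dn(x)\psi_\dn(x)\psi_\up(x)\,.
\end{equation}
We consider the Gibbs state $e^{-\beta H}/\Tr e^{-\beta H}$ on Fock space at
temperature $T=1/\beta$. The chemical potential $\mu$ is chosen such that the
expected number of fermions is $\rho|\Lambda|$. Expectations in this state are
denoted by $\langle\,\cdot\,\rangle_{\beta,\rho}$.

\subsection{Scattering Length}

The coupling constant is determined by the scattering length $a>0$ through
\begin{equation}\label{defg}
\frac1g=\half(-\Delta)^{-1}(0,0)-\frac1{8\pi a}\,,
\end{equation}
where the Green's function is the one on $\eps\Z^3$. The zero-range gas is the
limit $\eps\to0$ at fixed $a$, in which $g$ is of order $\eps$.

Let $\kappa_0>0$ be such that $\phi(x)=(-\Delta+\kappa_0)^{-1}(x,0)$ satisfies
$g\phi(0)=2$. Then $\phi(x-y)$ is a two-particle bound state of energy
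$-2\kappa_0$. As $\eps\to0$, we have $\kappa_0\to a^{-2}$ and
$\phi(x)\to e^{-|x|/a}/(4\pi|x|)$. A dimer at rest is annihilated by
\begin{equation}
b_0=\frac1{|\Lambda|^{1/2}\|\phi\|_2}\int_\Lambda dx\int_{\eps\Z^3}dy\,
\phi(x-y)\,\psi_\dn(y)\psi_\up(x)\,,
\end{equation}
where the fields are extended periodically.

\subsection{Ideal Gas of Dimers}

The density of dimers is at most $\rho/2$, and their kinetic energy is $k^2/2$.
If they were non-interacting bosons, the condensate density would be
$[\half\rho-\rho_c(\beta)]_+$, with
\begin{equation}
\rho_c(\beta)=\frac1{(2\pi)^3}\int_{\R^3}\frac{dk}{e^{\beta k^2/2}-1}
=\zeta(\mbox{$\frac32$})\,(2\pi\beta)^{-3/2}\,.
\end{equation}

\subsection{Main Theorem}

\begin{thm}[Condensation of dimers]\label{T1}
There are a universal constant $C$ and a function $\vartheta$, with
$\vartheta(t)\to0$ as $t\to0$, such that the following holds. For all
$a,\rho>0$ there exist $\eps_0,L_0>0$ such that
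\begin{equation}\label{main}
\frac{\langle b_0^\dagger b_0\rangle_{\beta,\rho}}{|\Lambda|}\ \geq\
\frac\rho2\,\big(1-\vartheta(a^3\rho)\big)-C\rho_c(\beta)
\end{equation}
for all $\eps\leq\eps_0$, all $L\geq L_0$ and all $\beta>0$.
\end{thm}

\noindent{\bf Remarks.}
\begin{itemize}
\item[1.] The limits $\eps\to0$, $L\to\infty$ and $\beta\to\infty$ can be taken
in any order, at fixed $a$ and $\rho$. For small $a^3\rho$ the continuum gas
thus has off-diagonal long-range order in the sense of Yang \cite{yang} for
$0\leq T\leq c\rho^{2/3}$, with a universal $c>0$.

\item[2.] In the thermodynamic limit the left side of (\ref{main}) cannot
exceed $\rho/2$. The bound is therefore sharp to leading order for
$T\ll\rho^{2/3}$.

\item[3.] We expect that one can take $C=1$, but we do not prove this. Nor does
the proof apply at unitarity or for $a<0$. It requires most particles to be in
the condensate.

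\item[4.] The scattering length for two dimers \cite{PSS} does not enter, and
no three- or four-body problem has to be solved. We do need stability of
(\ref{ham}) uniformly in $\eps$, and include a proof in Lemma~\ref{stab}. For
$N+1$ and $2+2$ particles, stability was shown by Moser and Seiringer \cite{MS}.

\item[5.] The flow used in Subsection~\ref{sflow} is a version of Polchinski's
equation \cite{pol,BBD}. Differential inequalities relating a coupling constant
to an external field are also familiar from \cite{ABF}. The new estimates are
the bound on the fluctuation term of the flow (Lemma~\ref{conv}), and the
passage from linear response to the state without field
(Subsections~\ref{snon} and~\ref{sshell}).
\end{itemize}

The proof occupies the rest of the paper. Subsections~\ref{spair}--\ref{sapr}
contain general tools. Subsections~\ref{sdim} and~\ref{sshort} establish order
up to a length somewhat larger than the mean particle distance. The remaining
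subsections extend it to all lengths. Each subsection opens with a description
of its purpose.

\numberwithin{equation}{subsection}

\section{Proof of Theorem~\ref{T1}}

By scaling we set $a=1$. We may assume that $\rho$ and $T\rho^{-2/3}$ are
smaller than suitable universal constants, since otherwise the right side of
(\ref{main}) can be made negative. We write $A\lesssim B$ for $A\leq CB$ with a
universal $C$. The symbol $o(\cdot)$ refers to $\rho\to0$, uniformly in the
other parameters. A term is called {\it negligible} if it vanishes as
$\eps\to0$ and $L\to\infty$, uniformly in $\beta$. We choose $\eps_0$ and $L_0$
such that these terms are below $\rho^{10}$, and we drop them from estimates
that contain larger errors. Averages over $\Lambda$ are denoted by
$\av=|\Lambda|^{-1}\int_\Lambda dx$.

\subsection{Pair Operators and External Fields}\label{spair}

We embed $H$ in a family of Hamiltonians, and record the equation of motion for
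pairs. Let $\Phi(x)=g\psi_\dn(x)\psi_\up(x)$. For $|u|\leq1/100$ and complex
functions $J,\tJ$ on $\Lambda$, let
\begin{align}
H(u,J,\tJ)&=H-u\int\Phi^\dagger\Phi-\int\big(J\Phi^\dagger+\tJ\Phi\big)\,,\\
p(u,J,\tJ)&=\frac1{\beta|\Lambda|}\ln\Tr e^{-\beta H(u,J,\tJ)}\,.
\end{align}
The coupling constant is now $g_u=g+g^2u$. We define $\kappa_u$ and
$\phi=\phi_u$ as before, with $g_u$ in place of $g$, and we set
\begin{equation}
K=-\Delta-\mu\,,\qquad E=-2(\mu+\kappa_u)\,,\qquad\gamma=2/\|\phi\|_2\,.
\end{equation}
Up to negligible terms, $\kappa_u=(1+8\pi u)^2$ and $d\kappa_u/du=\gamma^2/2$.
Expectations with respect to $e^{-\beta H(u,J,\tJ)}$ define
\begin{equation}
m(x)=\langle\Phi^\dagger(x)\rangle\,,\quad\tm(x)=\langle\Phi(x)\rangle\,,\quad
R(x)=\langle\Phi^\dagger(x)\Phi(x)\rangle-m(x)\tm(x)\,.
\end{equation}
Then
\begin{equation}\label{HJ}
\partial_up=\av(m\tm+R)\,.
\end{equation}
For $J=\tJ=h\geq0$, the functions $m=\tm$ and $R$ are constant.

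Let $\psi_\sigma(e)=\int e\,\psi_\sigma$ and $P(e)=\psi_\dn(e)\psi_\up(e)$.
For a symmetric kernel $f$, let $f_x=f(x,\cdot)$ and
$\Pp(f)=\int dx\,\psi_\dn(f_x)\psi_\up(x)$. For every vector $\xi$,
\begin{equation}\label{Pb}
\|\Pp(f)\xi\|\leq\int dx\,\|f_x\|_2\,\|\psi_\up(x)\xi\|\,,\qquad
\big\|[\Pp(f),\Pp(f)^\dagger]\big\|\leq\|f\|_2^2\,.
\end{equation}
Let $\Phi_J=(1+gu)\Phi+gJ$, which differs negligibly from $\Phi$. Abbreviating
$H(u,J,\tJ)$ by $H$ in commutators, we have
\begin{equation}\label{eom1}
[\psi_\up,H]=K\psi_\up-\psi_\dn^\dagger\Phi_J\,,\qquad
[\psi_\dn,H]=K\psi_\dn+\psi_\up^\dagger\Phi_J\,.
\end{equation}
Hence
\begin{gather}\label{eom2}
[\Pp(f),H]=\Pp(H_2f)-g\int dx\,f(x,x)J(x)+A(f)\,,\\ \nonumber
A(f)=\sum_\sigma\int dx\,\psi^\dagger_\sigma(x)\psi_\sigma(f_x)\Phi_J(x)\,.
\end{gather}
Here $H_2f=Kf+fK-g_uf(x,x)\delta(x-y)$ is the two-particle Hamiltonian. For a
state $\Gamma$ we write $\|X\|_\Gamma=\|X\Gamma^{1/2}\|_2$, with the
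Hilbert--Schmidt norm.

\subsection{Zeros of the Partition Function}\label{szero}

We need the Lee--Yang property for independent fields at all points of space
and imaginary time. We give a direct proof, and then list three correlation
inequalities. All orbitals $e$ in this subsection are real, and $K$ may be any
real symmetric operator.

\begin{lem}\label{LY}
Let $F(y,\widetilde y)$ be the trace of a product of factors
$e^{-\dG(tK+t')}$ and $1+cP(e)^\dagger P(e)$, with $t,t',c\geq0$, and of factors
$1+y_iP(e_i)^\dagger$ and $1+\widetilde y_jP(\widetilde e_j)$. Then $F$ has
non-negative coefficients, $F(\lambda y,\widetilde y/\lambda)=F(y,\widetilde y)$,
and $F\neq0$ if all variables have positive real part.
\end{lem}

\begin{proof}
Assume first that all $c$ vanish. The trace of a monomial factorizes into two
equal traces, one for each spin. By Wick's rule, the coefficient of
$\prod_{i\in I}y_i\prod_{j\in I'}\widetilde y_j$ is zero for $|I|\neq|I'|$.
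Otherwise it equals $F(0)(\det{\cal G}_{I,I'})^2$, where $\cal G$ is the real
matrix of contractions. The Cauchy--Binet formula gives
\begin{equation}
F=F(0)\det(y)\det\big(y^{-1}+{\cal G}\,\widetilde y\,{\cal G}^T\big)\,,
\end{equation}
with $y,\widetilde y$ viewed as diagonal matrices. The last matrix has positive
definite Hermitian part, so it is invertible.

The interaction is inserted one factor at a time, by the argument of Lieb and
Sokal \cite{LS}. Put $(1+zP^\dagger)(1+zP)$ in the place of $1+cP^\dagger P$.
This gives a polynomial $q(z)=q_0+q_1z+q_2z^2$ without zeros in $\Re z>0$. If
$q_2\neq0$ and $t>0$, then $q(t)/q_2$ is a product of two numbers with positive
real part, and hence it is not equal to $-c$. Thus $q(t)+cq_2\neq0$, and this
also holds if $q_2=0$. Hurwitz's theorem in the remaining variables allows us
to let $t\to0$.
\end{proof}

By Trotter's formula and Hurwitz's theorem, the lemma extends to traces
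containing factors $e^{-tH(u,J,\tJ)}$. In particular $p$ is analytic, and
$\Re m,\Re\tm\geq0$, for $\Re J,\Re\tJ>0$. Taking $\lambda=-i$ shows also that
\begin{equation}\label{upper}
F\neq0\quad\mbox{if all}\quad\Im y_i>0\,,\ \ \Im\widetilde y_j<0\,.
\end{equation}

Now let $J,\tJ\geq0$. Let each $O_i$ be an operator $\Pp(f)$ or
$\Pp(f)^\dagger$, with $f$ real and positive semidefinite, inserted into the
trace at some imaginary time. All correlation functions of the $O_i$ are
non-negative. A real polynomial $F_0+F_1y_1+F_2y_2+F_{12}y_1y_2$ without zeros
in $\Im y_1,\Im y_2>0$ satisfies $F_0F_{12}\leq F_1F_2$ (see \cite{bra}). We
decompose $f$ into rank one terms and use (\ref{upper}) to get
\begin{equation}\label{ray}
\langle O_1O_2\rangle\leq\langle O_1\rangle\langle O_2\rangle\ \ \mbox{(same type)},
\qquad
\langle O_1O_2\rangle\geq\langle O_1\rangle\langle O_2\rangle\ \ \mbox{(opposite type)}.
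\end{equation}

Next, suppose that $\langle O_i\rangle^2\leq M$ for all $i$, and
$\langle O_iO_j\rangle\leq M$ for all pairs of opposite type. Then
\begin{equation}\label{mom}
\langle O_1\cdots O_n\rangle\leq C_nM^{n/2}\,.
\end{equation}
This is a variant of Newman's inequalities \cite{new}. Indeed,
$\langle\prod_ie^{zO_i}\rangle=1+\pi_1z+\pi_2z^2+\dots$ has no zeros in
$\Re z>0$. It is thus a product of factors $1+c_1z+c_2z^2$ with $c_1,c_2\geq0$,
and its coefficients are bounded by those of $\exp(\pi_1z+\pi_2z^2)$. By
(\ref{ray}), $\pi_1^2$ and $\pi_2$ are at most $n^2M$.

Finally, let $X_\up$ and $Y_\dn$ be monomials in the operators $\psi(e)$ and
$\psi(e)^\dagger$ of the indicated spin. Let $X_P$ and $Y_P$ be the same
monomials with $P(e)$ in place of $\psi(e)$. Each term in the Trotter expansion
factorizes over the spins, and Schwarz's inequality gives
\begin{equation}\label{rp}
|\langle X_\up Y_\dn\rangle|^2\leq\langle X_P\rangle\langle Y_P\rangle\,.
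\end{equation}
This is Lieb's spin reflection positivity \cite{lieb}.

\subsection{A Priori Bounds}\label{sapr}

In this subsection we prove stability, locate the chemical potential, and
define the class of states with which we shall work.

\begin{lem}\label{stab}
Let $K'>0$ be real and translation invariant, and let
$0\leq g'K'^{-1}(0,0)\leq2$. Then
$H'=\dG(K')-g'\int\psi^\dagger_\up\psi^\dagger_\dn\psi_\dn\psi_\up\geq0$.
\end{lem}

\begin{proof}
The two-particle Birman--Schwinger kernel $g'\int_0^\infty dt\,e^{-tK'}(x,y)^2$
is non-negative, and its integral over $y$ is at most $1$. Hence $H'\geq0$ for
two particles. Letting $t'\to\infty$ in Lemma~\ref{LY}, we obtain (\ref{mom})
and (\ref{rp}) for vacuum expectations. Let $|I,I'\rangle$ be the normalized
vector in which the two spin directions occupy the sets of sites $I$ and $I'$.
By (\ref{mom}), $\langle I,I|e^{-tH'}|I,I\rangle$ is bounded as $t\to\infty$. By
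(\ref{rp}), so is $\langle I,I'|e^{-tH'}|I,I'\rangle$. Thus $\Tr e^{-tH'}$ is
bounded.
\end{proof}

Given $u$ and any state $\Gamma$, let $n$ be its mean density, $S$ its entropy
per unit volume, and
\begin{equation}
D=\av\|\Phi\|_\Gamma^2\,,\qquad
\Ee=|\Lambda|^{-1}\Tr[H(u,0,0)\Gamma]-\half En\,.
\end{equation}
The quantity $\Ee$ is the energy density in excess of the binding energy, and
$D$ is a multiple of Tan's contact \cite{tan}. Lemma~\ref{stab}, with
$K'=-\Delta+\kappa_{u'}$ and $g'=g_{u'}$, shows that
$\Ee+(\kappa_{u'}-\kappa_u)n-(u'-u)D\geq0$. Hence $\Ee\geq0$ and, optimizing
over $u'$,
\begin{equation}\label{cont}
|D-\half\gamma^2n|\lesssim\sqrt{n\Ee}+\Ee\,.
\end{equation}
For $M\geq1$ and small $c$, the lemma also applies to $g'=g_u$ and
$K'=-\Delta+\kappa_u+1-cM\,1(-\Delta>M^2)$. The density $n_M$ of particles with
momentum larger than $M$ therefore satisfies the first of the bounds
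\begin{equation}\label{tail}
n_M\lesssim\frac{n+\Ee}M\,,\qquad
S\lesssim(n+\Ee)\ln\Big(2+\frac1{n+\Ee}\Big)\,.
\end{equation}
The second follows from the first by subadditivity of the entropy, summing over
dyadic momentum shells. If $\Gamma$ is the Gibbs state of $H(u,J,J^*)$, a
comparison with the vacuum gives
\begin{equation}\label{gibbs}
\Ee+\half En\leq TS+2\|J\|_\infty\sqrt D\,.
\end{equation}

We also need two double commutators. Let $Q$ be a cube of side length
$1\ll\ell\leq L/2$. Let $0\leq\chi\leq1$ be a fixed smooth bump function,
rescaled to $Q$, and let $f(x,y)=\chi(x)\phi(x-y)\chi(y)$. Then $\|f\|_2^2$ is
of order $\ell^3$. We claim that, in any state $\Gamma$,
\begin{gather}\label{dc1}
\Big|\big\langle[[\Pp(f),H],\Pp(f)^\dagger]\big\rangle-E\|f\|_2^2\Big|
\lesssim\ell+\int_Q\Big((1+|E|)\sum_\sigma\|\psi_\sigma\|_\Gamma^2
+\|\Phi_J\|_\Gamma^2\Big),\\ \label{dc2}
[[\Pp(f),H],\Pp(f)]=-2\int_Qdx\,P(f_x)\Phi_J(x)\,.
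\end{gather}
The second formula is immediate from (\ref{eom2}). For the first, note that
$H_2f=Ef+[\chi,\Delta]\phi\chi+\chi\phi[\Delta,\chi]$ has operator norm
$O(1+|E|)$. The ground state representation gives
$\langle f,H_2f\rangle=E\|f\|_2^2+O(\ell)$. This takes care of
$[\Pp(H_2f),\Pp(f)^\dagger]=\langle f,H_2f\rangle-\dG(fH_2f)$. Moreover,
\begin{equation}\label{PhiP}
[\Phi_J(x),\Pp(f)^\dagger]
=2\chi(x)^2-g_u\sum_\sigma\psi_\sigma(f_x)^\dagger\psi_\sigma(x)\,.
\end{equation}
Every term in $[A(f),\Pp(f)^\dagger]$ is therefore an integral of
$\psi^\dagger(x)X\psi(x)$ or of $\psi^\dagger(x)X\Phi_J(x)$, with
$\|X\|\lesssim1$. This proves (\ref{dc1}).

In a Gibbs state the expectation in (\ref{dc1}) is non-negative. Taking
$\ell=L/2$ we conclude that, for constant $J$ and small $n$,
\begin{equation}\label{Elow}
E\geq-C(n+D)\,.
\end{equation}

Apply (\ref{cont})--(\ref{gibbs}) and (\ref{Elow}) to the state in
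Theorem~\ref{T1}, for which $u=J=0$ and $n=\rho$. We denote its value of $D$ by
$d$. The result is
\begin{equation}\label{defd}
d=\half\gamma^2\rho\,(1+o(1))\,,\qquad|\mu+\kappa_0|\lesssim d^{0.6}\,.
\end{equation}
From now on $\mu$ and $d$ are fixed, and $T\leq d^{2/3}$.

Let $s_*=d^{1/4}$ and $0<s\leq s_*$. The Gibbs state of $H(u,h,h)$ will be
called {\it admissible at level $s$} if
\begin{equation}
|u|\leq s\,,\qquad0\leq h\leq s\sqrt d\,,\qquad D<9d\,.
\end{equation}
The same inequalities show that all admissible states satisfy
\begin{equation}\label{adm}
n\lesssim d\,,\qquad\Ee\lesssim d^{5/4}\,,\qquad
D=\half\gamma^2n+o(d)\,,\qquad E\geq-Cd\,.
\end{equation}

\subsection{Formation of Dimers}\label{sdim}

The operator $\Phi(x)$ becomes singular as $\eps\to0$. We show here that in
admissible states it can be replaced by an operator that annihilates a dimer.

Fix a smooth, even function $\eta\geq0$ on $\R^3$ of bounded support, with
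$\int_{\eps\Z^3}dz\,\eta(X-z)=1$ for all $X\in\R^3$. (Convolve a fixed bump
function with the normalized characteristic function of a lattice cell.) Let
\begin{equation}
B(z)=\frac1{\|\phi\|_2}\iint_{\eps\Z^3\times\eps\Z^3}dx\,dy\,
\eta\Big(\frac{x+y}2-z\Big)\phi(x-y)\,\psi_\dn(y)\psi_\up(x)\,.
\end{equation}

\begin{lem}\label{dimer}
Let $W(z)=\Phi(z)-\gamma B(z)$. Then $\|W(z)\|_\Gamma^2=o(d)$, uniformly over
admissible states $\Gamma$.
\end{lem}

\begin{proof}
{\it Step 1.} Let $N$ be the number of particles in a cube of fixed size. We
claim that
\begin{equation}\label{trip}
\langle N\,1(N\geq3)\rangle=o(d)\,.
\end{equation}
Write $N=N_1+N_2$, where $N_1$ counts the particles in the finite-dimensional
space of functions that are constant on subcubes of side length $r$. By
translation invariance and (\ref{tail}), $\langle N_2\rangle$ is at most
$Cd(r^2M^2+1/M)$ times the volume of the cube. By (\ref{rp}) and (\ref{mom}),
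any three modes of the finite-dimensional space are simultaneously occupied
with probability $O(d^{3/2})$. Since
$N\,1(N\geq3)\leq3N_2+N_1\,1(N_1\geq3)$, the claim follows.

{\it Step 2.} Tile $\Lambda$, up to a negligible fraction, by cubes $Q$ of a
large, fixed side length $l$. For a configuration $\{x_i\}$, let
\begin{equation}
t_Q=\frac\pi2\min\Big\{1,\sum_i\big[2-{\rm dist}(x_i,\partial Q)\big]_+\Big\}\,.
\end{equation}
We localize $\Gamma$ with the partition of unity that consists of the products
over $Q$ of either $\cos t_Q$ or $\sin t_Q$. This multiplies the hopping
amplitudes by $1+O(\eps^2)$, and it affects only particles within distance $3$
of a boundary. The energy density thus changes by $O(d/l)$.

For a cube carrying the factor $\cos t_Q$, there is no particle near
$\partial Q$. We can therefore fix the number of particles of each spin in $Q$
at no cost. Call such a cube {\it isolated} if it contains at most two
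particles, and {\it good} if it contains exactly one of each spin. The excess
energy is the sum of the excess energies of the isolated cubes and that of all
remaining particles. Each term is non-negative by Lemma~\ref{stab}. The
expected sum over the isolated cubes is hence $\lesssim|\Lambda|(\Ee+d/l)$.

A non-empty isolated cube that is not good has energy at least $\kappa_u$. If a
cube is not isolated, then its $2$-neighborhood contains at least three
particles, or else it contains at most two and one of them is near
$\partial Q$. Together with (\ref{trip}), this shows that the density of
particles outside good cubes is $O(d/l)+o(d)$.

{\it Step 3.} Let $\xi$ be a normalized two-particle wave function in a good
cube, with excess energy $e$. At total momentum $k$, the operator $H_2-E$ is a
rank one perturbation of an operator bounded below by $2\kappa_u$. Its lowest
eigenvalue is at least $c\min\{k^2,1\}$. Let $\xi_1$ be the projection of $\xi$
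onto the bound states with $|k|\leq r<1$. Then $\|\xi-\xi_1\|^2\lesssim e/r^2$.
By (\ref{cont}) and (\ref{Pb}), the same bound holds for
$\int\|\Phi(\xi-\xi_1)\|^2$ and $\int\|B(\xi-\xi_1)\|^2$. If $F$ is the center
of mass wave function of $\xi_1$, then $\Phi(z)\xi_1=\gamma F(z)$ and
$B(z)\xi_1=\eta*F(z)$, up to negligible terms. Therefore
\begin{equation}\label{twob}
\int\|W\xi\|^2+\Big|\int\|\Phi\xi\|^2-\gamma^2\Big|\lesssim r+e/r^3\,.
\end{equation}

{\it Step 4.} The operator $\Phi^\dagger\Phi$ is a multiplication operator, so
the localization does not change $D$. By Step~2, (\ref{twob}) and (\ref{adm}),
the good cubes account for all of $D$, up to an error
\begin{equation}\label{errd}
C\big(r+(lr^3)^{-1}\big)d+o(d)\,.
\end{equation}
Let $z\in Q$ have distance at least $\sqrt l$ from $\partial Q$. By (\ref{Pb}),
we can restrict the kernel of $B(z)$ to points at distance more than $3$ from
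$\partial Q$, at the cost of an error $O(\sqrt d\,e^{-c\sqrt l})$ in norm. Then
$W(z)^\dagger W(z)$ commutes with the localization. If $Q$ is good, we apply
(\ref{twob}). Otherwise we use
$W^\dagger W\leq2\Phi^\dagger\Phi+2\gamma^2B^\dagger B$, together with
(\ref{errd}), (\ref{Pb}) and Step~2. We average over such $z$ and use the
translation invariance of $\Gamma$. The lemma follows by letting first $d\to0$,
then $l\to\infty$, and then $r\to0$.
\end{proof}

\subsection{Order at Short Distances}\label{sshort}

We now show that most dimers have momentum below $1/\ell_0$, where
\begin{equation}
\ell_0=d^{-0.37}
\end{equation}
(rounded to a multiple of $\eps$). It is essential that $\ell_0\gg d^{-1/3}$.

Let $\Gamma$ be admissible. Let $\Ll$ be the commutator with its Hamiltonian,
acting on Hilbert--Schmidt operators. Let $\nu_\Phi$ be the joint spectral
measure of the momentum $k$ and of $\Ll$, with spectral variable $\omega$, in
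the vector $(\Phi(0)-m)\Gamma^{1/2}$. Its total mass is $R$. We define $\nu_B$
and $\nu_W$ in the same way.

\begin{lem}\label{short}
For admissible states,
\begin{equation}
\nu_\Phi\big(\{|k|>1/\ell_0\}\cup\{\omega>4d^{2/3}\}\big)\lesssim T^{3/2}+o(d)\,.
\end{equation}
\end{lem}

\begin{proof}
By Lemma~\ref{dimer} it suffices to prove this for $\nu=\nu_B$.

{\it Step 1.} We first bound the density of particles that remain after a dimer
has been removed. Let $v$ be the periodization of $\exp(-c\sqrt{1+x^2})$, with
$c$ small. For any $z$, let
\begin{equation}
\xi_t=e^{-t\Ll}B(z)\Gamma^{1/2}\,,\qquad
n(t)=\sum_\sigma\int dx\,v(x)^2\|\psi_\sigma(x)\xi_t\|_2^2\,.
\end{equation}
We claim that, for $0\leq t\leq d^{-1/2}$,
\begin{equation}\label{nt}
\int_t^{t+1}dt'\,n(t')^{1/2}\lesssim d+d^{1/2}e^{-t/8}\,.
\end{equation}

The kernel of $B(z)$ is a real symmetric Hilbert--Schmidt kernel, multiplied on
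both sides by exponentially decaying functions. We split it into positive and
negative parts. It then suffices to treat $X=\Pp(f)$ in place of $B(z)$, where
$f\geq0$ and $\|f\|_2+\int dx\,\|f_x\|_2\lesssim1$. By (\ref{Pb}), the
log-convex function $\|\xi_t\|_2^2$ is $O(d)$ at $t=0$ and $O(1)$ at
$t=\beta/2$. In the range of $t$ considered, this and (\ref{mom}) give
\begin{equation}\label{xit}
\|\xi_t\|_2^2\lesssim d\,,\qquad\|\Phi(x)\xi_t\|_2\lesssim d\,,\qquad
\|\Gamma^{t/\beta}X\Gamma^{1/4-t/\beta}\|_4\lesssim1\,.
\end{equation}
For $\zeta=\psi_\sigma(e)\xi_t$, the last bound and H\"older's inequality imply
$\|e^{-\beta\Ll/4}\zeta\|_2\lesssim\|e\|_2$. By Jensen's inequality,
\begin{equation}\label{jen}
-\langle\zeta,\Ll\zeta\rangle\leq
2T\|\zeta\|_2^2\ln\big(C\|e\|_2^2/\|\zeta\|_2^2\big)\,.
\end{equation}

Take $e=|\Lambda|^{-1/2}ve^{iqx}$, divide by the eigenvalue $K(q)$ of $K$, and
sum over $q$ and $\sigma$. We use $x\ln(C/x)\leq x\ln(C/y)+y$ with
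$y=d^3/K(q)$. The sum of the right sides of (\ref{jen}) is then
$\lesssim T(n(t)|\ln d|+d^3)$. Let $V=vK^{-1}v$ and
$q(t)=\langle\xi_t,\dG(V)\xi_t\rangle$. By (\ref{eom1}), the sum of the left
sides is
\begin{equation}
\half q'(t)+\Re\langle\xi_t,\dG(VK)\xi_t\rangle
+\sum_\sigma\pm\,\Re\!\int dx\,
\big\langle\psi_{-\sigma}(x)\psi_\sigma(V_x)\xi_t,\Phi_J(x)\xi_t\big\rangle\,.
\end{equation}
For small $c$ we have $\Re VK\geq v^2/2$. Since $\|V_x\|_2\lesssim v(x)^2$, the
last term is $O(d\,n(t)^{1/2})$. Altogether,
\begin{equation}\label{qn}
q'(t)+\half n(t)\leq Cd^2\,.
\end{equation}

We have $q\leq2n$. Splitting $K^{-1}$ at momentum $M\geq1$ gives also
$q\lesssim Md+n/M^2$, so that $n\geq cq^3/d^2$ whenever $q\geq Cd$. Hence,
whatever the value of $q(0)$,
\begin{equation}
q(t)\lesssim d^2+d\,(1+t^{-1/2})e^{-t/4}\,.
\end{equation}
Integration of (\ref{qn}), over dyadic intervals near $t=0$, proves (\ref{nt}).

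{\it Step 2.} The kernel $e^{ik(x+y)/2}\phi(x-y)$ is an eigenfunction of $H_2$
with eigenvalue $E+k^2/2$, up to negligible terms. By (\ref{rp}) and
(\ref{mom}), $\|\psi_\sigma(e)\Phi(x)\|_\Gamma\lesssim d^{3/4}$ for real $e$
with $\|e\|_2\leq1$ and $\|e\|_1\lesssim1$. Hence the term $A$ in the equation
of motion (\ref{eom2}) for $B(0)$ satisfies
$|\langle\xi_t,A\Gamma^{1/2}\rangle|\lesssim d^{3/4}n(t)^{1/2}$. Let $F(k)$ be a
function whose inverse Fourier transform has $L^1$-norm $O(1)$. From (\ref{nt})
we obtain
\begin{equation}\label{disp}
\Big|\int_t^{t+1}dt'\int d\nu\,F(k)\big(\omega+\half k^2+E\big)e^{-\omega t'}\Big|
\lesssim d^{7/4}+d^{5/4}e^{-t/8}\,.
\end{equation}
Let $\nu_k$ denote the part of $\nu$ with momentum $k$. The commutator bound in
(\ref{Pb}) gives
\begin{equation}\label{kms}
\int d\nu\,e^{-\beta\omega}\lesssim1\,,\qquad
\int d\nu_k\,(e^{-\beta\omega}-1)\leq C/|\Lambda|\,.
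\end{equation}

Let $t_1=\lceil8|\ln d|\rceil$ and
$d\widetilde\nu=\int_{t_1}^{t_1+1}dt\,e^{-\omega t}\,d\nu$. By H\"older's
inequality and (\ref{kms}),
$\int_{\omega<0}d\nu\,(e^{-2\omega t_1}-1)\lesssim d^{3/2}$. Next we sum
(\ref{disp}), with $F=1$, over $t=0,\dots,t_1-1$. Since $E\geq-Cd$, this gives
$\int d\nu\,(1-e^{-\omega t_1})\leq Cd^{5/4}$. The total variation norms
$\delta_k=\|\nu_k-\widetilde\nu_k\|$ therefore satisfy
\begin{equation}\label{tv}
\sum_k\delta_k\lesssim d^{5/4}\,,\qquad
\int d\widetilde\nu_k\,(e^{-\beta\omega/2}-1)\leq C/|\Lambda|+\delta_k\,.
\end{equation}
The second bound follows from (\ref{kms}) and the convexity of
$t\mapsto\int d\nu_k\,e^{-\omega t}$ on $[0,\beta]$.

{\it Step 3.} For $y\geq0$ we have
$-\beta\omega/2\leq y+e^{-y}(e^{-\beta\omega/2}-1)$. We choose $y=\beta k^2/16$.
For $|k|\geq1/(2\ell_0)$ we have $E\geq-k^2/4$, and we find
\begin{equation}
\int d\widetilde\nu_k\,\big(\omega+\half k^2+E\big)\geq
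\frac{k^2}8\,\widetilde\nu_k(\R)
-2Te^{-\beta k^2/16}\big(C/|\Lambda|+\delta_k\big)\,.
\end{equation}
We insert this in (\ref{disp}) at $t=t_1$, with $F$ running through a smooth
dyadic partition of unity. The result is
\begin{equation}
\widetilde\nu(|k|>1/\ell_0)\lesssim d^{7/4}\ell_0^2+T^{3/2}+T\ell_0^2d^{5/4}
=T^{3/2}+o(d)\,.
\end{equation}
Finally, $\omega+2T(e^{-\beta\omega/2}-1)$ is non-negative, and it exceeds
$2d^{2/3}$ for $\omega>4d^{2/3}$. We take for $F$ a smooth cutoff at
$|k|\sim1/\ell_0$, and obtain from (\ref{disp}) and (\ref{tv})
\begin{equation}
d^{2/3}\,\widetilde\nu\big(|k|\leq1/\ell_0,\ \omega>4d^{2/3}\big)
\lesssim d^{7/4}+T\big(\ell_0^{-3}+d^{5/4}\big)=o(d^{5/3})\,.
\end{equation}
By (\ref{tv}), both estimates carry over to $\nu$.
\end{proof}

\subsection{Convexity in the Fields}\label{sconv}

The next lemma is the main consequence of the Lee--Yang property. It bounds the
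second derivative of the fluctuation $R$ in terms of those of $m$ and $\tm$. The
lower bound carries the small factor $\sqrt R$. The proof is in the appendix.

\begin{lem}\label{conv}
Let $J,\tJ>0$, and regard $m(x)$, $\tm(x)$ and $R(x)$ as functions of
$\zeta=(J,1/\tJ)$. Let primes denote derivatives at $t=0$ along a real line
$\zeta+tv$. Then $m''\geq0\geq\tm''$, and
\begin{equation}\label{R2}
-\sqrt R\,(m''-\tm'')\leq R''\leq(m+\sqrt R)\,(m''-\tm'')\,.
\end{equation}
If $|v|\leq\zeta$ pointwise, then in addition
\begin{equation}\label{R1}
m''\leq2m\,,\qquad-\tm''\leq2\tm\,,\qquad|R'|\leq2\sqrt{Rm\tm}\,.
\end{equation}
\end{lem}

For a real function $\theta$, we define the susceptibilities
\begin{equation}
\alpha(\theta)=-\partial_t^2\,p(u,J+t\theta,\tJ)\,,\qquad
G(\theta)=\partial_t\partial_{t'}\,p(u,J+t\theta,\tJ+t'\theta)
\end{equation}
at $t=t'=0$. The substitution $(J,\tJ)\to(\lambda J,\tJ/\lambda)$ leaves $p$
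unchanged and multiplies $\alpha$ by $\lambda^{-2}$. Hence
\begin{equation}\label{gauge}
\av\big(Jm''-\tJ\tm''\big)=2\alpha(\theta)\qquad\mbox{for }v=(\theta,0)\,.
\end{equation}
In particular $\alpha(\theta)\geq0$. By the lemma, $\alpha(\theta)$ is
decreasing in $J$ and increasing in $\tJ$.

For $J=\tJ=h>0$, the forms $\alpha$ and $G$ are given by even convolution
kernels, which are non-negative by (\ref{ray}). Their Fourier transforms are
non-negative as well, since
\begin{equation}\label{duh}
\widehat G(k)=|\Lambda|\int d\nu_{\Phi,k}\,\frac{1-e^{-\beta\omega}}\omega\,.
\end{equation}
Differentiation of $m(\lambda h,h/\lambda)=m/\lambda$ gives the Ward identity
\begin{equation}\label{ward}
\widehat\alpha(k)+\widehat G(k)\leq\widehat\alpha(0)+\widehat G(0)=m/h\,.
\end{equation}
We combine (\ref{duh}) and (\ref{ward}) with Lemma~\ref{short}. For admissible
states with $h>0$, and for $\ell_0\leq\ell\leq L$, this yields
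\begin{equation}\label{Rb}
R\leq CT^{3/2}+o(d)+\nu_\Phi\big(1/\ell<|k|\leq1/\ell_0\big)
+C\,\frac{d^{2/3}}{\ell^3}\,\frac mh\,.
\end{equation}

\subsection{Size of the Order Parameter}\label{spin}

We shall approach the point $(u,h)=(0,0)$ along the line
$(u,h)=(-s,s\sqrt d)$. Here we show that $m$ is close to $\sqrt d$ on this line,
provided $R$ is small nearby. Let $\delta>0$ be a small universal constant.

\begin{lem}\label{pin}
Suppose that $R\leq\delta^6d$ for all states that are admissible at level $s$
and satisfy $h/m\geq\delta^5s$. Then the state at $(-s,s\sqrt d)$ is admissible,
and it satisfies
\begin{equation}\label{line}
|m-\sqrt d|\leq\delta\sqrt d\,,\qquad R\leq\delta^6d\,.
\end{equation}
\end{lem}

\begin{proof}
The function $p(u,h,h)$ is convex. Its gradient is $(D,2m)$, which equals
$(d,0)$ at the origin. Hence
\begin{equation}\label{mono}
(D-d)u+2mh\geq0\,.
\end{equation}
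Consider a {\it characteristic}, i.e., a curve with $dh/du=-m$. By (\ref{HJ}),
$dm/du=\half\partial_hR$ along it. Thus $|dm/d\ln h|\leq\sqrt R$, by
(\ref{R1}). As long as the hypothesis applies, $m$ changes by less than
$\delta^2\sqrt d$ while $h$ decreases by a factor $\delta^3$. The bounds below
show, by continuity, that it continues to apply on the curves we use.

At $(-s,0)$ we have $D\leq d$. Suppose that $D=(1+\delta)d$ at $(-s,h_1)$ for
some $h_1\leq s\sqrt d$. Then (\ref{mono}) gives $h_1/m\geq\delta s/4$, so that
$m^2\geq(1+\delta-\delta^6)d$. We follow the characteristic until
$h=\delta^3h_1$. Along it, $1+\delta/3\leq m/\sqrt d\leq1+\delta$, and
therefore $u\leq-\delta s/4$. At the end point, (\ref{mono}) implies
$\delta^2/6\leq3\delta^3$, which is false. Hence $D<(1+\delta)d$ at
$(-s,s\sqrt d)$, and the hypothesis applies to this state.

Suppose next that $m=m_1\leq(1-\delta)\sqrt d$ there. We follow the
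characteristic until $h=\delta^3s\sqrt d$ or $u=s$. In the first case
$u\geq\delta s/4$ and $D-d\leq-\delta d/2$, which contradicts (\ref{mono}). In
the second case the left side of (\ref{mono}) equals
$-s(3m_1^2-2m_1\sqrt d+d)+O(\delta^2sd)$, which is negative.
\end{proof}

\subsection{Flow of the Susceptibilities}\label{sflow}

On the line, the susceptibility at $k=0$ is about $1/s$. We show that it is
smaller by a power of $s$ when $|k|$ is somewhat larger than $\sqrt s$.

\begin{lem}\label{flow}
Assume that (\ref{line}) holds at all levels in $[s,s_*]$. Then, at
$(-s,s\sqrt d)$ and for $0<|k|\leq\sqrt{s_*}$,
\begin{equation}\label{decay}
s\big(\widehat\alpha(k)+\widehat G(k)\big)\lesssim\big(s|k|^{-2.02}\big)^{1/3}\,.
\end{equation}
\end{lem}

\begin{proof}
We parametrize the line by $\tau=\ln(s_*/s)$, and set $\sx=s\widehat\alpha(k)$
and $\sy=s\widehat G(k)$. Both are non-negative, and $\sx+\sy\leq1+\delta$.

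{\it Step 1.} Let $\theta=\cos(kx)$, $v_1=(h\theta,0)$, $v_2=(0,\theta/h)$ and
$N=h^2\av\theta^2$. Let $\sM$ and $\sR$ be the Hessians of $\av(m-\tm)$ and
$\av R$ with respect to $\zeta$. Two differentiations of (\ref{HJ}) give
\begin{align}\label{f1}
(\partial_u-m\partial_h)\widehat\alpha
&=2\widehat\alpha\,\widehat G-\sR(v_1,v_1)/N\,,\\ \label{f2}
(\partial_u-m\partial_h)\widehat G
&=\widehat\alpha^2+\widehat G^2-\sR(v_1,v_2)/N\,.
\end{align}
By Lemma~\ref{conv}, $\sM\geq0$ and $-\sqrt R\,\sM\leq\sR\leq2m\sM$. The Hessian
of $\av(m+\tm)$ lies between $-\sM$ and $\sM$. By (\ref{gauge}),
$\sM(v_1,v_1)\lesssim m\sx$, and by (\ref{R1}), $\sM(v,v)\leq4m$ for
$|v|\leq\zeta$. Schwarz's inequality therefore gives
\begin{equation}
|\sR(v_1,v_2)|\lesssim m^2\sqrt\sx\,,\qquad
h^2|\partial_h\widehat G|\lesssim m\sqrt\sx\,,\qquad
h^2|\partial_h\widehat\alpha|\lesssim m\sx\,.
\end{equation}
Since $R$ is symmetric in $J$ and $\tJ$, the numbers $\sR(v_2,v_2)$ and
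$\sR(v_1,v_1)$ differ by twice the derivative of $\av R$ with respect to $\tJ$
in the direction $h\theta^2$. By (\ref{R1}), this is $O(m\sqrt R)$. The lower
bound on $\sR$ in the direction $v_1+v_2$ thus implies
$\sR(v_1,v_1)+\sR(v_1,v_2)\geq-Cm\sqrt R$.

Along the line, $d/d\tau=s(\partial_u-m\partial_h)+O(\delta)h\partial_h$. We
conclude that
\begin{align}\label{o1}
\dot\sx&\leq(-1+2\sy+C\delta)\,\sx\,,\\ \label{o2}
\dot\sy&\leq-\sy+\sy^2+C\sqrt\sx\,,\\ \label{o3}
\dot z&\geq z(1-z)-C\delta\,,\qquad\mbox{where }z=1-\sx-\sy\,.
\end{align}

{\it Step 2.} We claim that, at $\tau=0$,
\begin{equation}\label{init}
z(k)\geq\mbox{$\frac1{300}$}\qquad\mbox{for }\sqrt{s_*}\leq|k|\leq2\sqrt{s_*}\,.
\end{equation}
Let $u=-s_*$ and $h=s_*\sqrt d$. By (\ref{defd}), $E=\gamma^2s_*(1+o(1))$.
Consider the Gibbs state with $J=\tJ^*=h(1+it\theta)$, for real $|t|\leq1$. By
(\ref{cont})--(\ref{gibbs}), it satisfies $n,D\lesssim d$. We take the
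expectation of (\ref{eom2}) with
\begin{equation}
f(x,y)=|\Lambda|^{-1}e^{ik(x+y)/2}\,(K+k^2/4)^{-1}(x,y)\,.
\end{equation}
The left side vanishes, and $\langle A(f)\rangle=O(d)$. Up to negligible terms,
$\Pp(H_2f)$ equals $\av(e^{ikx}\Phi)$ times
\begin{equation}
\phi(0)-(K+k^2/4)^{-1}(0,0)=\|\phi\|_2^2\,(E/2+k^2/4)(1+o(1))\,.
\end{equation}
Therefore
\begin{equation}
\av(e^{ikx}\tm)=\frac{\av(e^{ikx}J)}{s_*+k^2/(2\gamma^2)}+o(\sqrt d)\,.
\end{equation}
For $J=h(1+it\theta)$ and $\tJ=h(1-it\theta)$, the function $\tm(x)$ is
analytic in $|t|<1$, with non-negative real part. It is hence $O(\sqrt d)$ for
complex $|t|\leq1/2$. By Vitali's theorem we may differentiate at $t=0$, and we
obtain $\sx+\sy=s_*/(s_*+k^2/(2\gamma^2))+o(1)$. Since $\gamma^2=32\pi+o(1)$,
this proves (\ref{init}).

{\it Step 3.} The kernel of $\alpha+G$ is non-negative, and
$1-\cos2t\leq4(1-\cos t)$. Together with $|z(0)|\leq\delta$, this implies
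\begin{equation}
z(k)\geq\mbox{$\frac14$}z(2k)-\delta\,.
\end{equation}
Suppose that $z(2k)\geq1/300$ at some time. For small $\delta$, (\ref{o3}) then
shows that $z(k)\geq1/300$ after a further time $1.01\ln4$, and at all later
times. By (\ref{init}) and induction, $z(k)\geq1/300$ as soon as
$s\leq c|k|^{2.02}$.

After a further time of order one, (\ref{o3}) gives $\sx+\sy\leq1/50$, and this
bound persists. From then on, $\dot\sx\leq-0.9\,\sx$ and
$\dot\sy\leq-0.9\,\sy+C\sqrt\sx$. Both quantities thus decay exponentially, at
a rate larger than $1/3$. This proves (\ref{decay}).
\end{proof}

\subsection{Nonlinear Response}\label{snon}

A small susceptibility in some direction implies that even a rather strong field
in this direction hardly raises the pressure. We prove this by analytic
continuation. For large $\ell$, let
\begin{equation}
Y=(\ln\ell)^{1/2}\,.
\end{equation}

\begin{lem}\label{nonl}
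Let $\theta$ be real, with $|\theta|\leq1$. Suppose that
$\alpha(\theta)+G(\theta)\leq\ell^{-1/250}m/h$ at $J=\tJ=h>0$. If $\ell$ exceeds
a universal constant, then
\begin{equation}
p\big(u,h(1+iY\theta),h(1-iY\theta)\big)\leq p(u,h,h)+hm\,.
\end{equation}
\end{lem}

\begin{proof}
Throughout the proof, $m$ denotes the value at $J=\tJ=h$. Let
\begin{equation}
F(b,t)=\frac{p\big(u,h(b+t\theta),h(b-t\theta)\big)-p(u,hb,hb)}{hm}\,.
\end{equation}
Consider fields with real part at least $h/2$ and modulus at most $6Yh$. Their
values lie within hyperbolic distance $2\ln Y+C$ of $h$ in the right half-plane.
Since $m(x)$ and $\tm(x)$ have non-negative real part, the Schwarz--Pick lemma
bounds them by $CY^2m$. Hence $|F|\lesssim Y^3$ for such fields.

Now let the fields be real, with values in $[h,4Yh]$. By monotonicity and
scaling, $\alpha(\theta)$ is at most $16Y^2$ times its value at $(h,h)$. The
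same is true with $J$ and $\tJ$ exchanged. The derivatives of $G(\theta)$ with
respect to the fields are mixed second derivatives of $m(x)$ and $\tm(x)$. The
Hessians of these functions are semidefinite. By Schwarz's inequality,
(\ref{gauge}) and (\ref{R1}), the derivative of $G(\theta)$ in a direction
bounded by $h$ is at most $Y^C(\alpha(\theta)m/h)^{1/2}$. Thus
$|G(\theta)|\leq Y^C\ell^{-1/500}m/h$ for all these fields. Since
$F(b,0)=\partial_tF(b,0)=0$, we obtain
\begin{equation}
|F(b,t)|\leq Y^C\ell^{-1/500}\qquad\mbox{for }b\in[2Y,3Y]\,,\ t\in[-Y,Y]\,.
\end{equation}

The two-constants theorem in the disc $|t|<3Y/2$ gives
$|F(b,iY)|\leq Y^C\ell^{-c}$ for these $b$. We apply the theorem once more, in
the domain $\{\Re b>\half,\ |b|<4Y\}$ slit along $[2Y,3Y]$. The harmonic measure
of the slit, seen from $b=1$, is at least $c/Y$. Hence
$|F(1,iY)|\leq Y^Ce^{-cY}\leq1$.
\end{proof}

\subsection{A Single Momentum Shell}\label{sshell}

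We can now bound the fluctuations between two length scales $\ell$ and $\ell'$.
The bound holds for all smaller fields at once, including $h=0$. The idea is to
measure the local order parameter, and then to apply a field adapted to the
outcome. Large fluctuations would raise the pressure by more than
Lemma~\ref{nonl} permits.

Let $\ell\geq\ell_0$ be a multiple of $\eps$. Let $\ell'\leq L$ be a multiple of
$\ell$, with $2\ell\leq\ell'\leq2\ell^{1.01}$, and let $s=\ell^{-2.08}$.

\begin{lem}\label{shell}
Assume that (\ref{line}) holds at all levels in $[s,s_*]$. Then every state
$\Gamma$ that is admissible at level $s$ satisfies
\begin{equation}\label{sh}
\nu_\Phi\big(1/\ell'<|k|\leq1/\ell\big)\lesssim\frac d{(\ln\ell)^{1/4}}
+\int d\nu_W\,\min\big\{(\ell'k)^2,1,(\ell k)^{-2}\big\}\,.
\end{equation}
\end{lem}

\begin{proof}
Let $h=s\sqrt d$, $H_s=H(-s,h,h)$ and $p_s=p(-s,h,h)$. Let $\overline\Gamma$ be
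the average of $\Gamma$ over global gauge transformations, which has at least
the entropy of $\Gamma$. We use the Gibbs state of $H_s$ as a trial state in the
variational principle for $\Gamma$. In admissible states the terms containing
$u$ and $h$ are $O(sd)$ per unit volume. Hence
\begin{equation}\label{near}
TS(\overline\Gamma)-|\Lambda|^{-1}\Tr[H_s\overline\Gamma]\geq p_s-Csd\,.
\end{equation}

{\it Step 1.} We place disjoint cubes of side length $\ell'$ in $\Lambda$,
covering at least $1/8$ of the volume. Each is divided into cubes $Q$ of side
length $\ell$. Let $\chi_Q$ and $f_Q=\chi_Q\phi\chi_Q$ be as in (\ref{dc1}),
for $u=-s$, and let
\begin{equation}
\Phi_Q=\frac{\int\chi_Q^2\Phi}{\int\chi_Q^2}\,,\qquad
B_Q=\frac{\gamma\,\Pp(f_Q)}{\|\phi\|_2\int\chi_Q^2}\,,\qquad
W_Q=\Phi_Q-B_Q\,.
\end{equation}
A superscript $\circ$ will mean that the mean over all $Q$ in the same large
cube has been subtracted. The average over $Q$ is denoted by ${\rm av}_Q$.

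By translation invariance,
${\rm av}_Q\|\Phi^\circ_Q\|_\Gamma^2=\int d\nu_\Phi\,F(k)$. Here $F$ is the
squared modulus of the normalized Fourier transform of $\chi_Q^2$, multiplied by
one minus the squared modulus of the mean of $e^{ikx}$ over the centers of the
$Q$ in a large cube. Thus $F\geq c$ for $1/\ell'<|k|\leq1/\ell$, and $F$ is
bounded by a constant times the minimum in (\ref{sh}). By (\ref{Pb}), $W_Q$
differs from $\int\chi_Q^2W/\int\chi_Q^2$ by $O(\sqrt d/\ell)$ in the norm
$\|\cdot\|_\Gamma$. It therefore suffices to show that
\begin{equation}\label{goal}
{\rm av}_Q\|B^\circ_Q\|_\Gamma^2\lesssim dY^{-1/2}+w^2\,,\qquad
w^2={\rm av}_Q\|W_Q^\circ\|_\Gamma^2\,.
\end{equation}

The operators $X_Q=\Im B_Q$ commute. We regard them as random variables in the
state $\overline\Gamma$. Gauge invariance gives
$\|B_Q^\circ\|_\Gamma^2\leq4\,{\mathbb E}(X_Q^\circ)^2$. Since $f_Q\geq0$ and
$\ell^{-3}\leq d$, the bounds (\ref{Pb}) and (\ref{mom}) imply
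\begin{equation}\label{four}
{\mathbb E}X_Q^4\lesssim d^2\,.
\end{equation}

{\it Step 2.} We measure all $X_Q$ with precision $\sigma=\sqrt d/Y$. Let $j$ be
a real, even function with $\int j^2=1$, whose Fourier transform is smooth and
supported in $[-1,1]$. By Poisson's formula,
$\sum_{n\in\Z}j(t-n)j(t'-n)={\mathbb E}\,e^{i\lambda(t-t')}$ for a symmetric
random variable $\lambda\in[-1,1]$. For $\vec n=(n_Q)$, let
$j_{\vec n}=\prod_Qj(X_Q/\sigma-n_Q)$. We write
$j_{\vec n}\overline\Gamma j_{\vec n}=\pi_{\vec n}\Gamma_{\vec n}$, with
probabilities $\pi_{\vec n}$ and states $\Gamma_{\vec n}$. Then
\begin{equation}\label{kick}
\sum_{\vec n}\pi_{\vec n}\Gamma_{\vec n}={\mathbb E}\,U\overline\Gamma U^\dagger\,,
\qquad U=\exp\Big(\frac i\sigma\sum_Q\lambda_QX_Q\Big)\,,
\end{equation}
with independent copies $\lambda_Q$ of $\lambda$. Moreover,
${\mathbb E}(\sigma n_Q-X_Q)^2\lesssim\sigma^2$.

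The operators $\overline\Gamma^{1/2}j_{\vec n}^2\overline\Gamma^{1/2}$ sum to
$\overline\Gamma$, and they are isospectral to $\pi_{\vec n}\Gamma_{\vec n}$.
The mean entropy of the $\Gamma_{\vec n}$ is thus smaller than that of
$\overline\Gamma$ by at most $-\sum\pi_{\vec n}\ln\pi_{\vec n}$. Since
${\mathbb E}n_Q^2\lesssim Y^2$, this is $\lesssim|\Lambda|\ell^{-3}\ln Y$.

To estimate the change in energy, let $\lambda_0=(\sigma\ell^3)^{-1}$. Note that
$\lambda_0\leq\min\{\sigma,d^{0.6}\}$. Conjugation with $U$ changes
$\psi(x)$, $\psi(f_{Q,x})$ and $B_Q$ by $O(\lambda_0)$ in operator norm. By
(\ref{PhiP}), it changes $\Phi(x)$ by $O(\lambda_0)$ in the norm
$\|\cdot\|_{\overline\Gamma}$. In all states $U\overline\Gamma U^\dagger$, the
integrand on the right side of (\ref{dc1}) is therefore $O(d)$. The integrand in
(\ref{dc2}) has expectation $O(\lambda_0)$, since its expectation in
$\overline\Gamma$ vanishes. For $H_s$ we have $|E|\lesssim d^{0.6}$. Hence the
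second derivative of $\Tr[H_sU\overline\Gamma U^\dagger]$ with respect to each
$\lambda_Q$ is $O(\lambda_0^2\ell^3d^{0.6})$.

We average over the $\lambda_Q$ one at a time. Altogether, the measurement
lowers the mean of the left side of (\ref{near}) by at most
\begin{equation}\label{cost}
C\big(d^{2/3}\ell^{-3}\ln Y+Y^2\ell^{-6}d^{-0.4}\big)\lesssim sd\,.
\end{equation}
The last inequality holds because $0.92\cdot0.37>1/3$ and $3.92\cdot0.37>1.4$.

{\it Step 3.} Let $M=\sqrt{Yd}$, and let $[\,\cdot\,]_M$ denote truncation to
$[-M,M]$. For each outcome $\vec n$, we set
\begin{equation}
t_Q=[\sigma n_Q^\circ]_M\,,\qquad\theta=\frac1{2M}\sum_Qt_Q^\circ\,\chi_Q^2\,.
\end{equation}
Then $|\theta|\leq1$, and $\theta$ has mean zero on every large cube. By
Poincar\'e's inequality, the momenta $|k|\leq\ell^{-1.02}$ contribute
$O(\ell^{-0.02})$ to $\av\theta^2$. By smoothness, the momenta $|k|>\sqrt{s_*}$
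contribute $O(1/\ell)$. For these two ranges we use (\ref{ward}). For the
remaining momenta, the right side of (\ref{decay}) is $O(\ell^{-0.006})$. Hence
Lemma~\ref{nonl} applies to $\theta$, for every $\vec n$.

We use $\Gamma_{\vec n}$ as a trial state for $H_s-2hY\int\theta\,\Im\Phi$, and
average over $\vec n$. Lemma~\ref{nonl}, (\ref{near}) and (\ref{cost}) give
\begin{equation}\label{gain}
{\rm av}_Q\sum_{\vec n}\pi_{\vec n}\,t_Q\,
\Tr[\Gamma_{\vec n}\,\Im\Phi_Q^\circ]\leq CM\sqrt d/Y=CdY^{-1/2}\,.
\end{equation}
We insert $\Im\Phi^\circ_Q=X_Q^\circ+\Im W_Q^\circ$. Let
$y^2={\rm av}_Q\,{\mathbb E}[X_Q^\circ]_M^2$. The variable $t_Q$ differs from
$[X_Q^\circ]_M$ by $O(\sigma)$ in mean square. The term $X_Q^\circ$ thus
contributes at least $y^2-C\sigma\sqrt d$ to (\ref{gain}). By Schwarz's
inequality and (\ref{kick}), the contribution of $W_Q^\circ$ is at most
$(y+C\sigma)(w+C\lambda_0)$ in absolute value. It follows that
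$y^2\lesssim dY^{-1/2}+w^2$. By (\ref{four}), removing the truncation adds at
most $Cd^2/M^2=Cd/Y$. This proves (\ref{goal}).
\end{proof}

\subsection{Choice of Parameters and Induction}

It remains to combine the estimates. We first fix $\delta$ as required in
Lemmas~\ref{pin} and~\ref{flow}. We then take $T^{3/2}/d$ and $d$ small,
depending only on $\delta$.

Starting from $\ell_0$, let $\ell_{i+1}$ be the largest multiple of $\ell_i$
that does not exceed $\min\{2\ell_i^{1.01},L\}$. We stop at the first index $I$
with $\ell_I>L/2$. Let $s_i=\ell_i^{-2.08}$.

The numbers $\ln\ell_i$, $i<I$, grow geometrically. The minima in (\ref{sh}),
for $(\ell,\ell')=(\ell_i,\ell_{i+1})$, have a sum that is bounded uniformly in
$k$. By Lemma~\ref{dimer}, the right sides of (\ref{sh}) therefore add up to at
most
\begin{equation}\label{sum}
C\big(d\,|\ln d|^{-1/4}+\|W(0)\|_\Gamma^2\big)=o(d)\,,
\end{equation}
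uniformly in $L$.

We claim that (\ref{line}) holds for all $s\in[s_I,s_*]$. Let $s_{-1}=s_*$, and
let $s\in[s_i,s_{i-1}]$ for some $0\leq i\leq I$. If $i\geq1$, we may assume
that the claim has been proved on $[s_{i-1},s_*]$. A state that is admissible at
level $s$ is also admissible at the levels $s_0,\dots,s_{i-1}$.
Lemma~\ref{shell} thus applies to all shells between $\ell_0$ and $\ell_i$. If
$h/m\geq\delta^5s$, then (\ref{Rb}) with $\ell=\ell_i$ and (\ref{sum}) give
\begin{equation}
R\leq CT^{3/2}+o(d)+C\delta^{-5}d^{2/3}\ell_i^{-0.92}\leq\delta^6d\,.
\end{equation}
Lemma~\ref{pin} now yields (\ref{line}) at level $s$. This completes the
induction.

Finally, let $\Gamma$ be the state in Theorem~\ref{T1}. It has $m=0$, and it is
admissible at every level. Every non-zero momentum satisfies
$|k|\geq2\pi/L>1/\ell_I$. Lemmas~\ref{short} and~\ref{shell}, together with
(\ref{sum}), show that
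\begin{equation}
\|\av\Phi\|_\Gamma^2=d-\nu_\Phi(k\neq0)\geq d-CT^{3/2}-o(d)\,.
\end{equation}
By Lemma~\ref{dimer}, we can replace $\av\Phi$ by
$\gamma\,\av B=\gamma|\Lambda|^{-1/2}b_0$. In view of (\ref{defd}), this is
(\ref{main}). The temperature entered only through upper bounds on $T$, so the
result is uniform as $\beta\to\infty$. This proves Theorem~\ref{T1}.

\appendix
\numberwithin{equation}{section}

\section{Appendix: Proof of Lemma~\ref{conv}}

The Trotter approximations converge locally uniformly in the fields, together
with their derivatives. It therefore suffices to prove the lemma for them. In
this case $m$, $\tm$ and $R$ are rational functions of $\zeta$. They are
homogeneous of degree $-1$, $1$ and $0$, respectively. Let $\mu(z)$,
$\widetilde\mu(z)$ and $r(z)$ denote their values at $z\zeta+v$.

Let $\Im z>0$. Then the bulk fields satisfy $\Im J>0$ and $\Im\tJ<0$. In
particular, all poles of the three functions are real. We insert the factor
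$(1+y\Phi^\dagger(x))(1+\widetilde y\Phi(x))$ into the trace. By (\ref{upper}),
\begin{equation}\label{A1}
(y^{-1}+\mu)(\widetilde y^{-1}+\widetilde\mu)+r\neq0
\qquad\mbox{for }\Im y>0>\Im\widetilde y\,.
\end{equation}
If only one of the two factors is inserted, we find
$\Im\mu\leq0\leq\Im\widetilde\mu$. Hence there are distinct real numbers
$\lambda_i$, and $a_i,c_i\geq0$, such that
\begin{equation}
\mu(z)=\sum_i\frac{a_i}{z+\lambda_i}\,,\qquad
\widetilde\mu(z)=\tm z+\tm'-\sum_i\frac{c_i}{z+\lambda_i}\,.
\end{equation}

By (\ref{A1}), $r$ is not a product of two numbers whose imaginary parts exceed
$-\Im\mu$ and $\Im\widetilde\mu$. Taking real multiples of $\sqrt r$ for the two
factors, we conclude that
\begin{equation}\label{A2}
(\Im\sqrt r)^2\leq(-\Im\mu)(\Im\widetilde\mu)\,.
\end{equation}
It follows that $r\geq0$ on the real axis, so that its poles have even order.
Approaching them vertically in (\ref{A2}), we see that they lie among the points
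$-\lambda_i$. They are double poles, with leading coefficient at most $a_ic_i$.
Since $r$ is bounded at infinity, the factorization of non-negative polynomials
shows that, for real $z$,
\begin{equation}
r(z)=\Big|r_\infty+\sum_i\frac{r_i}{z+\lambda_i}\Big|^2\,,\qquad
|r_\infty|^2=R\,,\qquad|r_i|^2\leq a_ic_i\,.
\end{equation}

We now set $z=1/t$ and use homogeneity. Along $\zeta+tv$ we obtain
\begin{gather}\label{A3}
m(t)=\sum_i\frac{a_i}{1+t\lambda_i}\,,\qquad
\tm(t)=\tm+\tm't-\sum_i\frac{c_it^2}{1+t\lambda_i}\,,\\
R(t)=\Big|r_\infty+\sum_i\frac{r_it}{1+t\lambda_i}\Big|^2\,.
\end{gather}
Thus $m=\sum a_i$, $m''=2\sum a_i\lambda_i^2\geq0$ and
$\tm''=-2\sum c_i\leq0$. Moreover,
\begin{equation}
R'=2\,\Re r_\infty^*\sum_ir_i\,,\qquad
R''=2\Big|\sum_ir_i\Big|^2-4\,\Re r_\infty^*\sum_ir_i\lambda_i\,.
\end{equation}
By Schwarz's inequality,
\begin{equation}
2\Big|\sum_ir_i\Big|^2\leq m|\tm''|\,,\qquad
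4\Big|\sum_ir_i\lambda_i\Big|\leq2\sqrt{m''|\tm''|}\leq m''-\tm''\,.
\end{equation}
This proves (\ref{R2}).

If $|v|\leq\zeta$, the fields are positive for $|t|<1$. The functions in
(\ref{A3}) are then finite and non-negative on this interval. Hence
$|\lambda_i|\leq1$, and therefore $m''\leq2m$. The inequality
$\tm(t)+\tm(-t)\geq0$ gives $\sum c_i\leq\tm$ in the limit $t\to1$. This implies
the other two bounds in (\ref{R1}). \qed

\end{document}
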